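\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{assumption}[lemma]{Assumption}
\newtheorem{remark}[lemma]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\bnu}{\boldsymbol{\nu}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cK}{\mathcal{K}}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{\bf Soliton resolution and asymptotic stability \\ of $N$-solitons in the KdV hierarchy for $H^{-1}$ data}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the mixed commuting flows of the KdV hierarchy for arbitrary real data in $H^{-1}(\R)$, with no smallness, decay or spectral assumption. We show that every solution splits into solitons, possibly infinitely many, and radiation that tends to zero in the uniformly local norm. The soliton positions are found up to $O(t^{1/3})$, and the limiting distribution of the radiation over velocities is computed from the transmission coefficient. Asymptotic stability of $N$-solitons under $H^{-1}$ perturbations follows for every dispersive equation of the hierarchy.
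\end{abstract}

\section{Introduction}

We consider the long-time behaviour of the mixed flows of the Korteweg--de Vries (KdV) hierarchy,
\begin{equation}\label{flow}
\frac{du}{dt}=\frac{\partial}{\partial x}\sum_{l=1}^M\nu_l\frac{\delta H_l}{\delta u},\qquad u(0)=u_0,
\end{equation}
where $u$ is real, $x\in\R$, the $H_l$ are the KdV Hamiltonians, and $(\nu_2,\dots,\nu_M)\neq0$. The KdV equation $u_t+u_{xxx}+6uu_x=0$ is generated by $H_2$. Since $H_1$ generates translations, we pass to a moving frame and take $\nu_1=0$. The flows are well posed in $H^{-1}(\R)$ \cite{KV19,KKL}, and for the KdV equation this is the largest Sobolev space with that property.

Our starting point is the paper of Kodama and Pelinovsky \cite{KP05}. Building on \cite{MS93}, they proved spectral stability of $N$-solitons in a mixed flow. They also described the evolution of a perturbed $N$-soliton in the KdV time, by means of the asymptotics of \cite{AK82} for rapidly decaying data. Orbital stability is now known in $H^{-1}$ \cite{KV22}, but it does not say what becomes of the perturbation. Results on that question are of two kinds.

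The first kind is perturbative. Asymptotic stability of one soliton was proved in weighted spaces in \cite{PW94} and in $H^{-1}$ in \cite{BK15}. For $N$-solitons it was proved in $H^1$ in \cite{MMT02} and in $L^2$ in \cite{AMV13}. Within the hierarchy these results concern the KdV equation, and they give convergence on a half-line $x>ct$, $c>0$, which the radiation leaves. In the fifth-order flow the solitons travel together with radiation of the same speed, so this mechanism is absent.

The second kind uses inverse scattering \cite{T75,ES83,GT09}. It allows large data but requires spatial decay. A general potential in $L^2$ may have infinitely many eigenvalues, embedded singular spectrum, and no Jost solutions. An inverse scattering transform for such potentials is the subject of the recent preprint \cite{IST26}, which we do not use. For the Benjamin--Ono equation, soliton resolution and $L^2$ asymptotic stability were obtained recently in \cite{GGM26,BKV26}. We know of no soliton resolution theorem for the KdV equation that covers all data in an unweighted Sobolev space.

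We prove such a theorem for all flows (\ref{flow}) and all $u_0\in H^{-1}$. Let $-\kappa_j^2$ be the negative eigenvalues of $L_u=-\partial_x^2-u$, let $\psi_j$ be real normalized eigenfunctions, and put
\begin{equation}\label{S}
S(u)=4\sum_j\kappa_j\psi_j^2 .
\end{equation}
This is the discrete part of the squared-eigenfunction expansion of $u$ \cite{DT79}. Our results are the following.
\begin{itemize}
\item The difference $u(t)-S(u(t))$ tends to zero in $H^{-1}$ on unit intervals, uniformly over the whole line. For $u_0\in H^1$ it tends to zero in $L^\infty(\R)$.
\item The $j$-th term of (\ref{S}) becomes a soliton of an explicit speed $v_j$, or part of a multisoliton if speeds coincide. Its position is $v_jt+(2\kappa_j^2)^{-1}\int_0^{v_jt}u_0\,dx+O(t^{1/3})$, with $u_0$ mollified in the integral.
\item The $H^{-1}$ norm of the radiation is distributed over the rays $x/t={\rm const}$ according to the group velocity, with a density given by the transmission coefficient.
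\item $N$-solitons are asymptotically stable under $H^{-1}$ perturbations. This holds in each dispersive flow of the hierarchy and in the mixed flow of \cite{KP05}.
\end{itemize}

The main step is to show that all limit points of translates of $u(t)$ are reflectionless. For translations alone this principle is due to Remling \cite{R11}, following \cite{BP00}. Kotani \cite{K13} obtained it for the KdV flow with special initial data, and Remling \cite{R15} raised the general question for Toda flows. We also borrow the use of trace formulae for slowly decaying potentials from \cite{DK99}, the Hardy space view of scattering from \cite{VY02}, and the Miura variable from \cite{BK15,KKL}. Choosing a scattering relation by the sign of the derivative of the phase is a weak form of an idea in \cite{DZ93}. The new ingredients are uniform bounds for renormalized Jost functions, a bound on the renormalizing phase by subharmonicity, and a passage to weak limits in the scattering relations. No inverse problem for rough data has to be solved.

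Section 2 collects the background, and Section 3 develops the renormalized scattering data. Soliton resolution is proved in Section 4. Section 5 follows the solitons in time. Section 6 treats the radiation and asymptotic stability, and Section 7 is a summary.

\section{Review of the KdV hierarchy and its scattering data}

The hierarchy is defined by $H_1=\frac12\int u^2$, $H_2=\frac12\int(u_x^2-2u^3)$ and
\[
\frac{\partial u}{\partial t_l}=\partial_x\frac{\delta H_l}{\delta u},\qquad
\partial_x\frac{\delta H_{l+1}}{\delta u}=-(\partial_x^3+4u\partial_x+2u_x)\frac{\delta H_l}{\delta u}.
\]
On the Schwartz space the flows are global and commute. We write $\Phi_\bt$ for the joint flow, where $\bt=(t_1,\dots,t_M)$; thus $\Phi_{xe_1}u=u(\cdot+x)$. By \cite[Theorem 1.1]{KKL}, each flow, and hence each $\Phi_\bt$, extends to a continuous map of $H^{-1}$ into itself. The solution of (\ref{flow}) is $u(t)=\Phi_{t\bnu}u_0$. We let $t\to+\infty$; negative times are covered by changing the sign of $\bnu$. Put
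\[
\Theta(k;\bt)=\sum_{l=1}^M t_l(2k)^{2l-1},\qquad \vartheta(\kappa;\bt)=-\sum_{l=1}^M t_l(-4\kappa^2)^{l-1}.
\]
The soliton speeds and the group velocity in (\ref{flow}) are
\[
v_j=\vartheta(\kappa_j;\bnu),\qquad V(k)=-\tfrac12\partial_k\Theta(k;\bnu).
\]
For the KdV equation, $v_j=4\kappa_j^2$ and $V(k)=-12k^2$.

For $u\in H^{-1}$, the operator $L_u$ is defined by its form on $H^1$. Its essential spectrum is $[0,\infty)$ and its negative eigenvalues are simple. We order them by $\kappa_1>\kappa_2>\cdots$ and set $\kappa_j=0$ after the last one, if there is a last one. The numbers $\kappa_j$ and, up to sign, the eigenfunctions $\psi_j\in H^1$ depend continuously on $u$. The diagonal Green function is
\[
g(x,z)=\langle\delta_x,(L_u-z)^{-1}\delta_x\rangle=\int\frac{d\rho_x(\lambda)}{\lambda-z},\qquad \rho_x(\{-\kappa_j^2\})=\psi_j(x)^2 .
\]
With the unitary Fourier transform, let $\|u\|_\eta^2=\int|\hat u(\xi)|^2(\xi^2+4\eta^2)^{-1}d\xi$, so that $\|u\|_{1/2}=\|u\|_{H^{-1}}$. The operator $K_\eta[u]=(\eta^2-\partial_x^2)^{-1/2}u(\eta^2-\partial_x^2)^{-1/2}$ has Hilbert--Schmidt norm $\eta^{-1/2}\|u\|_\eta$ \cite{KV19}. We work in the ball
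\[
\cB=\{u:\|u\|_{H^{-1}}\le1/8\}.
\]
There $\|K_\eta[u]\|\le1/4$ for $\eta\ge1/2$. Hence $\kappa_1<1/2$ and
\begin{equation}\label{gbound}
\tfrac45\le2\eta\,g(x,-\eta^2)\le\tfrac43,\qquad \sum_j\psi_j(x)^2\le g(x,-1)\le1 .
\end{equation}
In particular the partial sums $S_N$ of (\ref{S}) satisfy
\begin{equation}\label{tail}
0\le S(u)-S_N(u)\le4\kappa_{N+1}.
\end{equation}

We use the classical scattering theory for Schwartz potentials \cite{DT79,N85}. The Jost solutions $f_\pm(x,k)\sim e^{\pm ikx}$, $x\to\pm\infty$, and the coefficients $T$, $R$ satisfy
\begin{equation}\label{scat}
Tf_-=\overline{f_+}+Rf_+,\qquad |T|^2+|R|^2=1\qquad(k\in\R\setminus\{0\}),
\end{equation}
and $Tf_+f_-=-2ik\,g(x,k^2)$. The functions $f_\pm(0,k)$ and $T(k)\prod_j\frac{k-i\kappa_j}{k+i\kappa_j}$ are bounded and analytic in $\C_+$ and tend to $1$ at infinity. They extend continuously to $\R\setminus\{0\}$, where their moduli are even and positive. The last function has no zeros in $\C_+$. The zeros $i\mu_j$ of $f_\pm(0,k)$ correspond to Dirichlet eigenvalues on a half-line, so $\mu_j\le\kappa_j$. At $k=i\kappa_j$ we have $f_-=\gamma_jf_+$. Under $\Phi_\bt$, the function $T$ and the $\kappa_j$ are unchanged, while
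\begin{equation}\label{evol}
R\mapsto Re^{i\Theta(k;\bt)},\qquad \gamma_j\mapsto\gamma_je^{i\Theta(i\kappa_j;\bt)}=\gamma_je^{2\kappa_j\vartheta(\kappa_j;\bt)} .
\end{equation}

For $\eta>\kappa_1$, the function $w=\eta+\partial_x\log f_+(x,i\eta)$ solves the Miura equation
\begin{equation}\label{miura}
u=2\eta w-w'-w^2,
\end{equation}
and $\int w=\log T(i\eta)$. Integrating (\ref{miura}) and using the trace formula (see \cite[Section 2]{KV22}) gives
\begin{equation}\label{trace}
\|w\|_{L^2}^2=2\eta\log T(i\eta)-\int u=\sum_je_\eta(\kappa_j)+\frac4\pi\int_0^\infty\frac{s^2}{s^2+\eta^2}\log\frac1{|T(s)|}\,ds,
\end{equation}
where $e_\eta(\kappa)=2\eta\log\frac{\eta+\kappa}{\eta-\kappa}-4\kappa$. For $\kappa\le\eta/2$, this quantity is comparable to $\kappa^3/\eta^2$.

The $N$-solitons with parameters $\kappa_1,\dots,\kappa_N$ are exactly the Schwartz potentials with these eigenvalues and $R=0$ \cite{DT79}. They form a set that is bounded in every Sobolev space. We need one more fact, from \cite[Section 3]{KV22}. Let $P_1,\dots,P_A$ be multisolitons with disjoint sets of parameters, and let $|y_{a,n}-y_{b,n}|\to\infty$ for $a\ne b$. Then there are multisolitons $U_n$, whose parameter set is the union of these sets, such that
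\begin{equation}\label{molecule}
U_n-\sum_aP_a(\cdot-y_{a,n})\to0
\end{equation}
in $H^{-1}$, and so in $L^2$ by interpolation.

The scaling $u\mapsto c^2u(cx)$ preserves the hierarchy up to rescaling of the times, and it makes any bounded subset of $H^{-1}$ small as $c\to0$. The following normalization is therefore no restriction. We use it in all lemmas, propositions and proofs.

\begin{assumption}\label{small}
The initial datum satisfies $\|u_0\|_{H^{-1}}<1/16$.
\end{assumption}

A bounded subset of $H^s$ is called \emph{equicontinuous} if the $H^s$ norm of the frequencies $|\xi|>\eta$ tends to zero uniformly on it as $\eta\to\infty$. The next lemma is known in substance \cite{KV22,KKL}.

\begin{lemma}\label{lem-miura}
For $u\in\cB$ and $\eta\ge1/2$, equation (\ref{miura}) has a unique solution $w_\eta[u]$ of $L^2$ norm at most $1/4$. It is Lipschitz in $u\in H^{-1}$, and $\|w_\eta[u]\|_{L^2}\le\frac43\|u\|_\eta$. Its $L^2$ norm is conserved on the orbit $\{\Phi_\bt u_0\}$, and
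\begin{equation}\label{orbit}
\|\Phi_\bt u_0\|_\eta\le2\|u_0\|_\eta .
\end{equation}
If $u_0\in H^s$, $s\in\{-1,0,1\}$, then the orbit is bounded and equicontinuous in $H^s$.
\end{lemma}

\begin{proof}
Let $D=2\eta-\partial_x$. Then $\|D^{-1}u\|_{L^2}=\|u\|_\eta$, and the convolution kernel of $D^{-1}$ has $L^2$ norm $1/(2\sqrt\eta)$. So $w\mapsto D^{-1}(u+w^2)$ is a contraction of the ball of radius $1/4$, and the fixed point satisfies
\begin{equation}\label{compare}
\bigl|\,\|w\|_{L^2}-\|u\|_\eta\bigr|\le\frac{\|w\|_{L^2}^2}{2\sqrt\eta}\le\frac14\|w\|_{L^2}.
\end{equation}
For Schwartz $u$, the function $\exp\int_0^x(w-\eta)$ is a solution of $L_uf=-\eta^2f$ that decays at $+\infty$. Thus $w$ is the function in (\ref{trace}), whose norm is conserved. Applying (\ref{compare}) at times $0$ and $\bt$ gives (\ref{orbit}). Density extends both facts to $u_0$, and (\ref{orbit}) settles the case $s=-1$.

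For $s=0,1$, first take Schwartz data. Conservation of $H_1$ and $H_2$ bounds the orbit. On bounded subsets of $L^2$, (\ref{compare}) gives $\|w\|_{L^2}^2=\|u\|_\eta^2+O(\eta^{-7/2})$. On bounded subsets of $H^1$, the contraction works in $H^1$ for large $\eta$, with $\|w\|_{H^1}=O(\eta^{-1})$ and $\|w-u/2\eta\|_{L^2}=O(\eta^{-2})$. Expanding $\|u\|_\eta^2=\|w-D^{-1}w^2\|_{L^2}^2$ then gives $\|w\|_{L^2}^2=\|u\|_\eta^2+\frac1{8\eta^4}\int u^3+O(\eta^{-5})$. In the two cases we obtain
\begin{align*}
\int\frac{\xi^2|\hat u|^2}{\xi^2+4\eta^2}\,d\xi&=2H_1-4\eta^2\|w\|_{L^2}^2+O(\eta^{-1}),\\
\int\frac{\xi^4|\hat u|^2}{\xi^2+4\eta^2}\,d\xi&=2H_2-8\eta^2H_1+16\eta^4\|w\|_{L^2}^2+O(\eta^{-1}).
\end{align*}
So the left sides exceed their initial values by at most $O(\eta^{-1})$. By approximation and lower semicontinuity this holds for all $u_0\in H^s$, and equicontinuity follows.
\end{proof}

We say that $p_n\to p$ \emph{locally} if $\zeta p_n\to\zeta p$ in $H^{-1}$ for every $\zeta\in C_c^\infty$.

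\begin{lemma}\label{lem-local}
An equicontinuous sequence $p_n\in\cB$ has a subsequence that converges locally to some $p\in\cB$. Along any such subsequence, $w_\eta[p_n]\to w_\eta[p]$ in $L^2_{\rm loc}$. For every $x$, the Green functions $g(x,z)$ converge for $z\in\C_+$, the measures $\rho_x$ converge vaguely, and $S(p_n)(x)\to S(p)(x)$.
\end{lemma}

\begin{proof}
For equicontinuous sequences, weak convergence implies local convergence. The sequence $w_n=D^{-1}(p_n+w_n^2)$ is equicontinuous in $L^2$, hence precompact in $L^2_{\rm loc}$. Every limit point solves (\ref{miura}) for $p$, and so equals $w_\eta[p]$.

The functions $(L_{p_n}+\eta^2)^{-1}\delta_x$ are bounded in $H^1$. By local convergence of $p_n$, every weak limit point solves $(L_p+\eta^2)h=\delta_x$. Thus $g(x,-\eta^2)$ converges for all $\eta\ge1$. Vitali's theorem gives convergence in $\C_+$, and hence vague convergence of $\rho_x$. Finally, $S(p)(x)=4\int_{\lambda<0}|\lambda|^{1/2}d\rho_x$, and all the measures are supported in $[-1/4,\infty)$.
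\end{proof}

\section{Renormalized scattering data}

Let $u\in\cB$ be a Schwartz function. Write $f_\pm(k)=f_\pm(0,k)$ and $G(k)=-2ik\,g(0,k^2)$. The Jost functions are not bounded uniformly on $\cB$, because they contain a factor $e^{ic/k}$ with $c$ of the size of $\int_{\R_\pm}u$. We remove this factor by normalizing at $k=i$. For a function with $h(i)>0$, put $h^\sharp(k)=h(k)h(i)^{-i/k}$. Let $\alpha=\log T(i)$ and $\beta=\beta(u)=\log f_+(i)$, and define
\[
\cT=T^\sharp,\qquad F_+=f_+^\sharp=f_+e^{-i\beta/k},\qquad F_-=f_-^\sharp\,G(i)^{i/k}=f_-e^{i(\alpha+\beta)/k},
\]
\[
\cR=Re^{2i\beta/k},\qquad A_\pm=\cT F_\pm .
\]
Note that $|\log G(i)|\le1$ by (\ref{gbound}), and that renormalization does not change moduli on the real axis. We have $\cT F_+F_-=G$. The relation (\ref{scat}) becomes $\cT F_-=\overline{F_+}+\cR F_+$. Together with its conjugate, it gives
\begin{equation}\label{relations}
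\overline{\cT}A_-=\overline{A_+}+\cR\,\frac{\overline{\cT}}{\cT}\,A_+,\qquad
\overline{\cT}A_+=\overline{A_-}-\overline{\cR}A_-\qquad(k>0).
\end{equation}
We shall use the finite measure $d\sigma=s^2(1+s^2)^{-2}ds$ on $(0,\infty)$, the half-annuli $\Omega_\epsilon=\{k\in\C_+:\epsilon<|k|<2\epsilon\}$, and the functions
\[
B_\mu(k)=\frac{k-i\mu}{k+i\mu}\Bigl(\frac{1+\mu}{1-\mu}\Bigr)^{i/k},\qquad
\cK(k,s)=\frac{2(1+k^2)(1+s^2)}{\pi ik(s^2-k^2)} .
\]

\begin{lemma}\label{lem-bounds}
Let $h$ be one of $f_+$, $f_-$, $1/T$, and let $i\mu_j$ be its zeros in $\C_+$. Then
\begin{gather}
\sum_j\kappa_j^3+\int\log\frac1{|T|}\,d\sigma\le C\|u\|_{H^{-1}}^2,\qquad
\int\bigl(|Tf_\pm|^2+|f_\pm|^{-2}\bigr)d\sigma\le C,\label{apriori}\\
h^\sharp(k)=\prod_jB_{\mu_j}(k)\,\exp\int\cK(k,s)\log|h(s)|\,d\sigma(s).\label{rep}
\end{gather}
The following bounds hold uniformly over Schwartz functions $u\in\cB$.
\begin{itemize}
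\item[(a)] $F_\pm$ and $1/\cT$ are bounded on compact subsets of $\C_+$.
\item[(b)] For $0<\epsilon\le1$, the area mean of $|\log|h^\sharp||$ over $\Omega_\epsilon$ is at most $C\epsilon^{-3}$.
\item[(c)] For a compact interval $I\subset(0,\infty)$ and $k\in I+i(0,1]$, we have $|\cT(k)|\le C_I$ and $|A_\pm(k)|\le C_I(\im k)^{-1/2}$.
\end{itemize}
\end{lemma}

\begin{proof}
The first bound in (\ref{apriori}) is (\ref{trace}) with $\eta=1$. From (\ref{scat}), for $k>0$,
\[
2\re G=|Tf_+|^2+|Tf_-|^2,\qquad 2\re(1/G)=|f_+|^{-2}+|f_-|^{-2}.
\]
Both $g(0,z)$ and $-1/g(0,z)$ are Herglotz functions. Keeping only the absolutely continuous parts of their measures, we get
\[
\frac1\pi\int_0^\infty\frac{\re G}{1+s^2}\,ds\le g(0,-1),\qquad
\frac4\pi\int\re\frac1G\,d\sigma\le\frac{\partial_zg(0,-1)}{g(0,-1)^2}\le\frac{4}{3g(0,-1)} .
\]
With (\ref{gbound}), this proves (\ref{apriori}). Since
\begin{equation}\label{logf}
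\bigl|\log|f_\pm|\bigr|\le\log\frac1{|T|}+|Tf_\pm|+|f_\pm|^{-1}
\end{equation}
on the real axis, it follows that $\sum\mu_j^3+\int|\log|h||\,d\sigma\le C$.

The canonical factorization and the properties listed in Section 2 give
\[
h(k)=e^{ic/k}\prod_j\frac{k-i\mu_j}{k+i\mu_j}\,\exp\Bigl(\frac2{\pi i}\int_0^\infty\frac{k\log|h(s)|}{s^2-k^2}\,ds\Bigr)
\]
with real $c$, because a singular factor can only be supported at $k=0$. The operation $\sharp$ is multiplicative and removes $e^{ic/k}$. Applying it to each factor gives (\ref{rep}).

For $k$ in a compact subset of $\C_+$, the kernel $\cK$ is bounded and $\log|B_\mu|\le C\mu^3$. This gives (a).

The mean of $|s^2-k^2|^{-1}$ over $\Omega_\epsilon$ is at most $C(s^2+\epsilon^2)^{-1}$, so that of $|\cK(k,s)|$ is at most $C\epsilon^{-3}$. The mean of $|\log|B_\mu||$ is at most $C(\mu/\epsilon)^3$. For $\mu\le\epsilon/2$ this follows from Taylor's formula, and otherwise the mean is $O(\mu/\epsilon)$. This gives (b).

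Let $I'\subset(0,\infty)$ be a compact interval containing $I$ in its interior, and let $P_k$ be the Poisson kernel. For $k\in I+i(0,1]$, (\ref{rep}) gives
\[
\log|h^\sharp(k)|=\int_{I'}P_k(s)\log|h(s)|\,ds+O(1).
\]
Since $|T|\le1$, this bounds $\cT$. By Jensen's inequality it also gives $|A_\pm(k)|^2\le C(1+\int_{I'}P_k|Tf_\pm|^2ds)\le C/\im k$.
\end{proof}

The factor that we removed depends on time. The next lemma shows that it varies much more slowly than the dispersive phase $\Theta$. Put
\[
\Lambda(\bt)=1+\sum_{l=1}^M|t_l|^{1/(l+1)} .
\]

\begin{lemma}\label{lem-drift}
If $u$ and $\Phi_\bt u$ are Schwartz functions in $\cB$, then
\begin{equation}\label{drift}
|\beta(\Phi_\bt u)-\beta(u)|\le C_M\Lambda(\bt).
\end{equation}
If $u=q+r'$, where $q,r$ are Schwartz functions of $L^2$ norm at most $1$, then
\begin{equation}\label{mass}
\Bigl|2\beta(u(\cdot+x))+\int_x^\infty q\Bigr|\le C .
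\end{equation}
\end{lemma}

\begin{proof}
Mark the quantities of $\Phi_\bt u$ by a tilde, and put $b=\tilde\beta-\beta$. Consider
\[
X=T\tilde f_+f_-e^{i\Theta/2},\qquad Y=T\tilde f_-f_+e^{-i\Theta/2},\qquad Z=X-Y .
\]
By (\ref{evol}), the poles of $X$ and $Y$ at $i\kappa_j$ cancel in $Z$. By (\ref{scat}) and (\ref{evol}), $Z=2i\im(\tilde f_+\overline{f_+}e^{i\Theta/2})$ on $\R\setminus\{0\}$. Also $Z$ is bounded near $0$. Hence $Z$ extends by reflection to an entire function with $|Z(\bar k)|=|Z(k)|$. Since $\log^+|Z|$ is subharmonic, its mean $a(\epsilon)$ over $\Omega_\epsilon$ is nondecreasing in $\epsilon$.

We have $\log(T\tilde f_+f_-)(i)=b+\log G(i)$ and $\log(T\tilde f_-f_+)(i)=-b+\log\tilde G(i)$. By Lemma \ref{lem-bounds}(b), the functions $\log|X|-\re(ib/k)$ and $\log|Y|+\re(ib/k)$ therefore have mean absolute value $O(E_\epsilon)$ on $\Omega_\epsilon$, where
\[
E_\epsilon=\epsilon^{-3}+\sum_l|t_l|\epsilon^{2l-1},\qquad 0<\epsilon\le1 .
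\]
Now use the elementary inequalities
\[
\bigl|\log^+|X|-\log^+|Y|\bigr|-\log2\le\log^+|Z|\le\log^+|X|+\log^+|Y|+\log2 .
\]
They show that $a(\epsilon)$ differs by $O(E_\epsilon)$ from the mean of $|\re(ib/k)|$. That mean is $c_0|b|/\epsilon$, with an absolute constant $c_0>0$. The inequality $a(\epsilon/2)\le a(\epsilon)$ thus forces $|b|\le C\epsilon E_\epsilon$. Taking $\epsilon=\Lambda(\bt)^{-1/2}$ gives (\ref{drift}).

For (\ref{mass}), let $w=w_1[u]$. Then $\beta(u(\cdot+x))=-\int_x^\infty w$ and $2w=q+(r+w)'+w^2$. Integrate the last identity against a smooth step that rises from $0$ to $1$ on $[x,x+1]$. All the errors are bounded by the $L^2$ norms of $q$, $r$ and $w$.
\end{proof}

We now approximate $u_0$. Put
\begin{equation}\label{qr}
q=(1-\partial_x^2)^{-1}u_0,\qquad r=-q',\qquad m(x)=\int_0^xq .
\end{equation}
Then $u_0=q+r'$ and $\|q\|_{L^2}^2+\|r\|_{L^2}^2=\|u_0\|_{H^{-1}}^2$. A sequence $u_n=q_n+r_n'$ is called \emph{admissible} if $q_n,r_n\in C_c^\infty(\R\setminus\mathbb Z)$, $(q_n,r_n)\to(q,r)$ in $L^2$, and $\|q_n\|_{L^2}^2+\|r_n\|_{L^2}^2<16^{-2}$. Such a sequence converges to $u_0$ in $H^{-1}$, and its terms stay smooth when cut at an integer. Given any $u_0^{(n)}\to u_0$ in $H^{-1}$ and any $\bt_n$, density and continuity of each $\Phi_{\bt_n}$ provide an admissible sequence with
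\begin{equation}\label{shadow}
\|\Phi_{\bt_n}u_n-\Phi_{\bt_n}u_0^{(n)}\|_{H^{-1}}\to0 .
\end{equation}

\begin{lemma}\label{lem-compact}
Let $u_n$ be admissible, with scattering data $T_n$, $R_n$, $\kappa_{j,n}$, and let $m_n=\int_0^\infty q_n$.
\begin{itemize}
\item[(a)] The functions $\cT_n$ and $R_ne^{-im_n/k}$ converge in $\sigma$-measure. The limit $\cT$ of $\cT_n$ is nonzero almost everywhere.
\item[(b)] $\log|T_n|\to\log|\cT|$ in $L^1\bigl((0,\infty),s^2(1+s^2)^{-1}ds\bigr)$.
\item[(c)] $\sup_n\sum_{j>N}\kappa_{j,n}^3\to0$ as $N\to\infty$.
\end{itemize}
\end{lemma}

\begin{proof}
For $p\in C_c^\infty$, consider the transfer matrix and the diagonal unitary matrices
\[
\mathsf M(p)=\begin{pmatrix}1/\overline T&R/T\\ \overline R/\overline T&1/T\end{pmatrix},\qquad
\mathsf D(c)=\begin{pmatrix}e^{ic/2k}&0\\0&e^{-ic/2k}\end{pmatrix}.
\]
We first claim that $\mathsf M(p)-\mathsf D(\int p)\to0$ in measure as $\|p\|_{H^{-1}}\to0$. By (\ref{apriori}), $|T|\to1$ and $R\to0$ in measure. For $k$ in a compact subset of $(0,\infty)$, the kernel $\cK(k,s)$ is a bounded function of $k$ times $(s-k)^{-1}$, plus a bounded term. So (\ref{apriori}), (\ref{rep}) and the weak $(1,1)$ bound for the Hilbert transform give $T^\sharp\to1$ in measure. Finally $T=T^\sharp e^{i\alpha/k}$, and $2\alpha-\int p\to0$ by (\ref{trace}). This proves the claim.

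Put $\mathsf N(p)=\mathsf D(-\int_0^\infty p)\,\mathsf M(p)\,\mathsf D(-\int_{-\infty}^0p)$. Cut $u_n=u_n^-+u_n^0+u_n^+$ at the integers $\pm\ell$. All three pieces lie in $\cB$, and $\sup_n\|u_n^\pm\|_{H^{-1}}\to0$ as $\ell\to\infty$. Since $\mathsf M(u_n)=\mathsf M(u_n^+)\mathsf M(u_n^0)\mathsf M(u_n^-)$, we have
\[
\mathsf N(u_n)=\mathsf P_+\mathsf N(u_n^0)\mathsf P_-,\qquad
\|\mathsf P_\pm-1\|=\bigl\|\mathsf M(u_n^\pm)-\mathsf D(\textstyle\int u_n^\pm)\bigr\| .
\]
The norms $\|\mathsf N(u_n)\|\le2/|T_n|$ are bounded in measure by (\ref{apriori}). Hence $\mathsf N(u_n)-\mathsf N(u_n^0)\to0$ in measure as $\ell\to\infty$, uniformly in $n$.

In the variables $f$ and $y=f'+r_nf$, the Schr\"odinger equation reads
\begin{equation}\label{system}
f'=y-r_nf,\qquad y'=r_ny-(q_n+r_n^2+k^2)f .
\end{equation}
The coefficients converge in $L^1(-\ell,\ell)$, and $y=f'$ at $\pm\ell$. So $\mathsf N(u_n^0)$ converges for every fixed $\ell$ and $k>0$. It follows that $\mathsf N(u_n)$ converges in measure. Its entries satisfy
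\[
\mathsf N_{22}=\cT_n^{-1}\exp\bigl(-i\|w_1[u_n]\|_{L^2}^2/2k\bigr),\qquad \mathsf N_{12}/\mathsf N_{22}=R_ne^{-im_n/k},
\]
and $|\mathsf N_{22}|\ge1$. This proves (a).

We have $1/|T|=\cosh\log\|\mathsf M\|$ and $\log\cosh(a_1+a_2+a_3)\le3\sum\log\cosh a_i$. Thus $\log(1/|T_n|)$ is at most three times the sum of the same quantities for the three pieces. By (\ref{apriori}), the outer pieces contribute little to the $L^1(\sigma)$ norm when $\ell$ is large. For the middle piece, (\ref{system}) gives $1/|T|\le C_{\ell,\eta}/k$ on $(0,\eta]$. So $\log|T_n|$ is uniformly $\sigma$-integrable on $(0,\eta]$. By (\ref{trace}), $\int_\eta^\infty\log(1/|T_n|)\,ds\le C\|u_n\|_\eta^2$, which is uniformly small for large $\eta$. Together with (a), this proves (b).

Impose Dirichlet conditions at the $2\ell+1$ integers in $[-\ell,\ell]$. The part of the form inside $[-\ell,\ell]$ becomes nonnegative, by $\|K_{1/2}[u_n^0]\|\le1/4$ and Poincar\'e's inequality. The min-max principle gives $\kappa_{j+2\ell+1}(u_n)\le\kappa_j(u_n^-+u_n^+)$. Now (c) follows from (\ref{apriori}).
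\end{proof}

Interlacing two admissible sequences shows that $\cT$ depends only on $u_0$. We define the modulus of the transmission coefficient of $u_0$ by $|T|=|\cT|$. By (b) and (c), the trace formula passes to the limit without loss:
\begin{equation}\label{trace0}
\|w_\eta[u_0]\|_{L^2}^2=\sum_je_\eta(\kappa_j)+\int_0^\infty d\omega_\eta,\qquad
d\omega_\eta(k)=\frac4\pi\,\frac{k^2}{k^2+\eta^2}\log\frac1{|T(k)|}\,dk .
\end{equation}

\section{Soliton resolution in the KdV hierarchy}

We now take weak limits in (\ref{relations}). Let $Q$ be the open first quadrant.

\begin{lemma}\label{lem-hardy}
Let $h_n$ be analytic in $Q$ and continuous up to $(0,\infty)$, and let $I\subset(0,\infty)$ be a compact interval. Suppose that $h_n$ is bounded in $L^2(I)$ and that $|h_n(k)|\le C(\im k)^{-1/2}$ on $I+i(0,1]$.
\begin{itemize}
\item[(a)] If $h_n\to h$ locally uniformly in $Q$, then $h(s+i0)$ exists for almost every $s\in I$ and is the weak limit of $h_n$ in $L^2(I)$.
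\item[(b)] Let $\phi_n$ be analytic in a fixed neighbourhood of $I$ and real on $I$. Suppose that $\phi_n/\lambda_n\to\phi$ uniformly there, where $\lambda_n\to+\infty$ and $\phi'>0$ on $I$. Then $e^{i\phi_n}h_n\to0$ weakly in $L^2(I)$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\Sigma$ consist of the three upper sides of the rectangle $I+i[0,1]$. For $k$ inside the rectangle, Cauchy's formula gives
\[
h_n(k)=\int_IP_k(s)h_n(s)\,ds+\frac1{2\pi i}\int_\Sigma h_n(\zeta)\Bigl(\frac1{\zeta-k}-\frac1{\zeta-\bar k}\Bigr)d\zeta .
\]
Pass to the limit along a weakly convergent subsequence, using dominated convergence on $\Sigma$. As $k$ tends to an interior point of $I$, the integral over $\Sigma$ tends to zero. So the weak limit equals $h(s+i0)$, which proves (a).

For (b) it suffices to integrate over subintervals of $I$. There are $c,\delta>0$ such that $\im\phi_n(k)\ge c\lambda_n\im k$ on $I+i[0,\delta]$ for large $n$. Deform the subinterval to the upper sides of a rectangle of height $\delta$. The integral is then at most $C\int_0^\delta y^{-1/2}e^{-c\lambda_ny}dy+Ce^{-c\lambda_n\delta}$, which tends to zero.
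\end{proof}

\begin{proposition}\label{prop-limit}
Let $u_n$ be admissible, let $|\bt_n|\to\infty$ with $\bt_n/|\bt_n|\to\mathbf d$, and suppose that $p_n=\Phi_{\bt_n}u_n\to p$ locally. Along a subsequence, the functions $F_\pm$ and $1/\cT$ of $p_n$ converge locally uniformly in $\C_+$. The limits, denoted by the same letters, satisfy $\cT F_+F_-=G$, where $G(k)=-2ik\,g(0,k^2)$ is computed for $p$. The zeros of $1/\cT$ are the points $i\kappa_j$ of $u_0$, and they are simple. For almost every $k>0$, the boundary values satisfy
\begin{equation}\label{reflectionless}
G=|F_+|^2\quad\text{if }\ \partial_k\Theta(k;\mathbf d)>0,\qquad
G=|F_-|^2\quad\text{if }\ \partial_k\Theta(k;\mathbf d)<0 .
\end{equation}
\end{proposition}

\begin{proof}
The subsequence exists by Lemma \ref{lem-bounds}(a). Since $\cT_n(i)=1$ and $\kappa_{j,n}\to\kappa_j$, Hurwitz's theorem identifies the zeros of $1/\cT$. Lemma \ref{lem-local} gives $\cT F_+F_-=G$.

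By (\ref{apriori}) and Lemma \ref{lem-bounds}(c), Lemma \ref{lem-hardy} applies to $\cT_n$ and $A_{\pm,n}$. So $A_{\pm,n}$ converges weakly in $L^2_{\rm loc}(0,\infty)$ to the boundary value of $A_\pm=\cT F_\pm$. The function $\cT_n$ is the same for $p_n$ and $u_n$, so the boundary value of $\cT$ is the limit in Lemma \ref{lem-compact}(a).

By (\ref{evol}), the renormalized reflection coefficient of $p_n$ is
\[
\cR_n=\bigl(R_ne^{-im_n/k}\bigr)e^{i\phi_n},\qquad \phi_n(k)=\Theta(k;\bt_n)+\frac{2\beta(p_n)+m_n}{k}.
\]
By Lemma \ref{lem-drift}, $2\beta(p_n)+m_n=O(\Lambda(\bt_n))=o(|\bt_n|)$. Thus $\phi_n/|\bt_n|\to\Theta(\cdot\,;\mathbf d)$.

The factors $\cT_n$, $\overline{\cT_n}/\cT_n$ and $R_ne^{-im_n/k}$ are bounded by $1$ and converge in measure. Multiplication by them therefore commutes with weak limits in $L^2(I)$. Suppose that $\partial_k\Theta(\cdot\,;\mathbf d)>0$ on $I$. By Lemma \ref{lem-hardy}(b), the last term of the first relation in (\ref{relations}) tends weakly to zero. Hence $\overline\cT A_-=\overline{A_+}$ on $I$. This means $\cT F_-=\overline{F_+}$, and so $G=|F_+|^2$.

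If $\partial_k\Theta(\cdot\,;\mathbf d)<0$ on $I$, apply the lemma to $e^{-i\phi_n}A_{-,n}$ in the second relation. It gives $\cT F_+=\overline{F_-}$, and so $G=|F_-|^2$.
\end{proof}

\begin{proposition}\label{prop-rigid}
Let $u_0^{(n)}\to u_0$ in $H^{-1}$ and $|\bt_n|\to\infty$, and suppose that $\Phi_{\bt_n}u_0^{(n)}\to p$ locally. Then, for every $x$, the Green function of $p$ satisfies
\begin{equation}\label{positive}
-2ik\,g(x,k^2+i0)>0\quad\text{for almost every }k>0 .
\end{equation}
Moreover $p=S(p)$.
\end{proposition}

\begin{proof}
Choose $u_n$ as in (\ref{shadow}) and pass to a subsequence along which $\bt_n/|\bt_n|$ converges. The polynomial $\partial_k\Theta(\cdot\,;\mathbf d)$ has finitely many zeros, and the boundary values of a nonzero Herglotz function vanish only on a null set. So (\ref{reflectionless}) gives (\ref{positive}) at $x=0$. Replacing $\bt_n$ by $\bt_n+xe_1$ gives it for all $x$.

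In the rest of the proof, $\kappa_j$ and $\psi_j$ refer to $p$. Fix $x$, and let $h(z)=2\sqrt{-z}\,g(x,z)$ for $z\in\C_+$. The harmonic function $\arg h=\arg\sqrt{-z}+\arg g$ takes values in $(-\pi/2,\pi)$. Its boundary values vanish almost everywhere on $(0,\infty)$ by (\ref{positive}), and on $(-\infty,-1/4)$ by (\ref{gbound}). On $(-1/4,0)$ they lie in $[0,\pi]$. Also $h(-\eta^2)\to1$ as $\eta\to\infty$. Therefore
\[
h(z)=\exp\Bigl(\frac1\pi\int_{-1/4}^0\frac{\arg h(\lambda+i0)}{\lambda-z}\,d\lambda\Bigr).
\]
Thus $\im h\ge0$ in $\C_+$, and $h$ is analytic off $[-1/4,0]$ with $h(\infty)=1$. So $h-1$ is the Cauchy transform of a finite positive measure on $[-1/4,0]$. Away from $0$, this measure is given by the poles of $g$. It has no atom at $0$, because $y|h(iy)|=O(\sqrt y)$ as $y\to0$. Hence
\[
2\eta\,g(x,-\eta^2)-1=\sum_j\frac{2\kappa_j\psi_j(x)^2}{\eta^2-\kappa_j^2}.
\]
After multiplication by $2\eta^2$, the right side tends to $S(p)$ uniformly as $\eta\to\infty$.

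On the other hand, for $\zeta\in C_c^\infty$ the resolvent series gives
\[
\int\zeta\Bigl(g(x,-\eta^2)-\frac1{2\eta}\Bigr)dx=\sum_{l\ge1}{\rm tr}\bigl(K_\eta[\zeta]K_\eta[p]^l\bigr).
\]
The first term equals $\eta^{-1}\langle\zeta,(4\eta^2-\partial_x^2)^{-1}p\rangle$. The remaining terms add up to at most $2\eta^{-3}\|\zeta\|_{L^\infty}\|p\|_\eta^2=o(\eta^{-3})$. So $2\eta^2(2\eta g-1)\to p$ in distributions, and $p=S(p)$.
\end{proof}

Fix a nonzero $\zeta_0\in C_c^\infty$, and define the uniformly local norms
\[
\|f\|_{H^s_{\rm ul}}=\sup_{y\in\R}\|\zeta_0f(\cdot+y)\|_{H^s}.
\]

\medskip
\noindent{\bf Soliton Resolution Theorem:} {\em For every real $u_0\in H^{-1}(\R)$,
\begin{equation}\label{resolution}
\bigl\|\Phi_\bt u_0-S(\Phi_\bt u_0)\bigr\|_{H^{-1}_{\rm ul}}\to0\qquad\text{as }\ |t_2|+\dots+|t_M|\to\infty .
\end{equation}
The convergence is uniform for $u_0$ in compact subsets of $H^{-1}$. For $u_0\in L^2$ it holds in $L^2_{\rm ul}$, and for $u_0\in H^1$ it holds in $L^\infty(\R)$.}

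\begin{proof}
Suppose that (\ref{resolution}) fails to hold uniformly on a compact set. Absorbing the translation $y$ into $t_1$, we find $u_0^{(n)}\to u_0$ and $|\bt_n|\to\infty$ such that $p_n=\Phi_{\bt_n}u_0^{(n)}$ satisfies $\|\zeta_0(p_n-S(p_n))\|_{H^{-1}}\ge c>0$. By (\ref{orbit}) and Lemma \ref{lem-local}, along a subsequence $p_n\to p$ locally, and $S(p_n)\to S(p)$ pointwise and boundedly. This contradicts $p=S(p)$.

For a fixed $u_0\in L^2$, Lemma \ref{lem-miura} shows that $p_n\to p$ in $L^2_{\rm loc}$, and the same argument applies. For $u_0\in H^1$ the convergence is locally uniform, so $p_n(0)-S(p_n)(0)\to0$. This gives the statement in $L^\infty$.
\end{proof}

\section{Time evolution of solitons}

From now on the $\kappa_j$ are those of $u_0$, and $\psi_j(x;\bt)$ is the eigenfunction for $\Phi_\bt u_0$. The function $m$ is defined in (\ref{qr}).

\begin{proposition}\label{prop-loc}
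For each eigenvalue there is a constant $C_j$, depending on $u_0$ and $M$, such that for all $x$ and all $\bt$ with $t_1=0$,
\begin{equation}\label{loc}
\psi_j(x;\bt)^2\le\exp\Bigl(-2\kappa_j\Bigl|x-\vartheta(\kappa_j;\bt)-\frac{m(x)}{2\kappa_j^2}\Bigr|+C_j\Lambda(\bt)\Bigr).
\end{equation}
\end{proposition}

\begin{proof}
Let $u_n$ be admissible, let $n$ be large, and write $\kappa=\kappa_{j,n}$. For any $p$ on the orbit of $u_n$, define
\[
\Gamma_j(p)=\log|\gamma_j|+(\alpha+2\beta)/\kappa ,
\]
so that $|F_-(i\kappa)|=e^{\Gamma_j}|F_+(i\kappa)|$. The residue of $G=\cT F_+F_-$ at $i\kappa$ equals $i\psi_j(0)^2$. The residue of $\cT_n$ is bounded in $n$, because every limit point of $1/\cT_n$ has a simple zero at $i\kappa_j$. The values $F_\pm(i\kappa)$ are bounded by Lemma \ref{lem-bounds}(a). Hence the eigenfunction of $p$ satisfies
\begin{equation}\label{psiGamma}
\psi_j(0)^2\le C|F_+F_-|(i\kappa)\le C_je^{-|\Gamma_j(p)|}.
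\end{equation}
By (\ref{evol}) and both parts of Lemma \ref{lem-drift},
\begin{equation}\label{Gamma}
\Gamma_j(\Phi_{\bt+xe_1}u_n)=\Gamma_j(u_n)+2\kappa\bigl(\vartheta(\kappa;\bt)-x\bigr)+\frac1\kappa\int_0^xq_n+O(\Lambda(\bt)),
\end{equation}
uniformly in $n$ and $x$. Take $\bt=0$ and a point $x$ with $\psi_j(x;0)\ne0$. Then (\ref{psiGamma}) and (\ref{Gamma}) show that $\Gamma_j(u_n)$ is bounded. For general $x$ and $\bt$, insert (\ref{Gamma}) in (\ref{psiGamma}) and let $n\to\infty$.
\end{proof}

We return to $u(t)=\Phi_{t\bnu}u_0$, and write $\psi_j(x,t)$ for its eigenfunctions. They are bounded in $H^1$, since $\|K_{1/2}\|\le1/4$. From
\[
\kappa_j^2\|\psi_j\|_{H^1}^2\le\|\psi_j'\|_{L^2}^2+\kappa_j^2=\langle u,\psi_j^2\rangle\le\tfrac14\|\psi_j\|_{L^\infty}\|\psi_j\|_{H^1}
\]
we get $\|\psi_j\|_{L^\infty}\ge4\kappa_j^2$. Let $x_j(t)$ be any point where $\psi_j(\cdot,t)^2$ is maximal. Since $\Lambda(t\bnu)=O(t^{1/3})$, (\ref{loc}) gives
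\begin{equation}\label{implicit}
x_j(t)=v_jt+\frac{m(x_j(t))}{2\kappa_j^2}+O(t^{1/3}).
\end{equation}
As $|m(x)-m(y)|\le|x-y|^{1/2}$, it follows that $x_j(t)=v_jt+O(t^{1/2})$.

In a mixed flow, different solitons may have the same speed. Call a finite set $J$ of eigenvalue indices \emph{closed} if $v_i\ne v_j$ whenever $j\in J$ and $i\notin J$. The speed is a nonconstant polynomial in $\kappa^2$. It is therefore finite-to-one, and injective for small $\kappa>0$. If there are infinitely many eigenvalues, it follows that $\{1,\dots,N\}$ is closed for all large $N$.

\begin{proposition}\label{prop-profile}
Let $J$ be closed and $t_n\to\infty$. Along a subsequence there are a partition $J=\bigcup_aJ_a$, multisolitons $P_a\in\cB$ with parameters $\{\kappa_j\}_{j\in J_a}$, and points $y_{a,n}$ with the following properties.
\begin{itemize}
\item[(a)] $y_{a,n}=x_j(t_n)$ for some $j\in J_a$, and $|y_{a,n}-y_{b,n}|\to\infty$ for $a\neq b$.
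\item[(b)] $u(\cdot+y_{a,n},t_n)\to P_a$ locally.
\item[(c)] For $j\in J_a$, the functions $\psi_j(\cdot+y_{a,n},t_n)$ converge in $L^2\cap L^\infty$ to limits $\varphi_j$, and $P_a=4\sum_{j\in J_a}\kappa_j\varphi_j^2$.
\end{itemize}
\end{proposition}

\begin{proof}
Pass to a subsequence along which each difference $x_i(t_n)-x_j(t_n)$, $i,j\in J$, is either bounded or divergent. This defines the classes $J_a$. Choose an index in each class to define $y_{a,n}$. Fix $a$. Along a further subsequence, $u(\cdot+y_{a,n},t_n)$ has a local limit $P_a$, and $\psi_i(\cdot+y_{a,n},t_n)$ has a weak limit $\varphi_i$ in $H^1$ for every $i$. For $i\notin J$ we have $\varphi_i=0$ by (\ref{loc}), because $J$ is closed.

By Lemma \ref{lem-local}, the measure $\rho_x$ of $P_a$ equals $\sum_i\varphi_i(x)^2\delta_{-\kappa_i^2}$ on $(-\infty,0)$. Hence the negative eigenvalues of $P_a$ are the $-\kappa_i^2$ with $\varphi_i\ne0$, and each such $\varphi_i^2$ is the square of a normalized eigenfunction. No $L^2$ norm is lost for these $i$. So the convergence is strong in $L^2$, and in $L^\infty$ by the $H^1$ bound.

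If $\varphi_i\ne0$, uniform convergence shows that $x_i(t_n)-y_{a,n}$ is bounded, so $i\in J_a$. Conversely, if $i\in J_a$, the lower bound on $\|\psi_i\|_{L^\infty}$ gives $\varphi_i\ne0$.

By Proposition \ref{prop-rigid}, $P_a=4\sum_{J_a}\kappa_j\varphi_j^2$. This function is continuous and vanishes at infinity, so the $\varphi_j$ decay exponentially. The eigenvalue equations then show that $P_a$ is a Schwartz function. By (\ref{positive}) and (\ref{scat}), $|f_+(x,k)|^2+R(k)f_+(x,k)^2$ is real for all $x$ and all $k>0$. Letting $x\to+\infty$ gives $R=0$. Thus $P_a$ is a multisoliton.
\end{proof}

\noindent{\bf Time Evolution Theorem:} {\em Let $u(t)$ solve (\ref{flow}) with real $u_0\in H^{-1}(\R)$. For every eigenvalue, as $t\to\infty$,
\begin{equation}\label{position}
x_j(t)=v_jt+\frac1{2\kappa_j^2}\int_0^{v_jt}(1-\partial_x^2)^{-1}u_0\,dx+O(t^{1/3}).
\end{equation}
For every closed set $J$ there are multisolitons $U_J(t)$ with parameters $\{\kappa_j\}_{j\in J}$ such that
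\begin{equation}\label{shape}
\Bigl\|4\sum_{j\in J}\kappa_j\psi_j(\cdot,t)^2-U_J(t)\Bigr\|_{L^2(\R)}\to0 .
\end{equation}
If the speeds are distinct, as they are in each single flow of the hierarchy, then for every $N$,
\begin{equation}\label{sech}
\limsup_{t\to\infty}\Bigl\|u(t)-\sum_{j\le N}2\kappa_j^2\sech^2\bigl(\kappa_j(\cdot-x_j(t))\bigr)\Bigr\|_{H^{-1}_{\rm ul}}\le C\kappa_{N+1},
\end{equation}
where $C$ depends only on $\|u_0\|_{H^{-1}}$.}

\begin{proof}
Since $m(x_j(t))-m(v_jt)=O(t^{1/4})$, (\ref{implicit}) gives (\ref{position}). Undoing the scaling in Assumption \ref{small} changes the width of the mollifier $(1-\partial_x^2)^{-1}$, and this changes the integral only by $O(1)$.

By Proposition \ref{prop-profile} and (\ref{molecule}), every sequence $t_n\to\infty$ has a subsequence along which the $L^2$ distance from $4\sum_J\kappa_j\psi_j^2$ to the set of these multisolitons tends to zero. This gives (\ref{shape}). If $J=\{j\}$, the limit profile is a one-soliton with its maximum at the origin, so we may take $U_J(t)=2\kappa_j^2\sech^2(\kappa_j(\cdot-x_j(t)))$. Now (\ref{sech}) follows from (\ref{resolution}) and (\ref{tail}).
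\end{proof}

\begin{remark}
Since $q\in L^2$, formula (\ref{position}) gives $x_j(t)=v_jt+o(t^{1/2})$. The exponent $1/2$ cannot be lowered. Let $U$ be an $N$-soliton and $u_0=U+\delta(1+x^2)^{-a/2}$, with $\delta>0$ and $1/2<a<2/3$. For small $\delta$ the perturbation is small in any given Sobolev norm, yet in the KdV flow $x_j(t)-4\kappa_j^2t$ is asymptotic to a positive multiple of $t^{1-a}$. So the constant asymptotic phases in the Time Evolution Theorem of \cite{KP05} need spatial decay, as assumed in its proof; closeness in $H^N$ is not enough. An example of logarithmic drift was given earlier in \cite{MM05}.
\end{remark}

\section{Radiation and asymptotic stability of $N$-solitons}

The radiation vanishes locally, but it keeps its share of the conserved quantity (\ref{trace0}). We now determine where that share is located.

\begin{proposition}\label{prop-energy}
Let $\eta\ge1$, and let $v\in\R$ be different from all $v_j$. Then
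\begin{equation}\label{energy}
\lim_{t\to\infty}\int_{vt}^\infty w_\eta[u(t)]^2dx=\mathcal E_\eta(v):=\sum_{v_j>v}e_\eta(\kappa_j)+\omega_\eta\{k>0:V(k)>v\}.
\end{equation}
\end{proposition}

\begin{proof}
It suffices to prove this along a subsequence of an arbitrary sequence $t_n\to\infty$. Put $\bt_n=t_n(\bnu+ve_1)$. Choose $u_n$ as in (\ref{shadow}) with $u_0^{(n)}=u_0$, and let $p_n=\Phi_{\bt_n}u_n$. By Lemma \ref{lem-miura} we may replace the integral in (\ref{energy}) by $\int_0^\infty w_\eta[p_n]^2$.

By (\ref{loc}) and (\ref{tail}), $S(u(t_n))(x+vt_n)\to0$ for each $x$. Every local limit of $p_n$ is therefore $p=S(p)=0$. So $w_\eta[p_n]\to0$ in $L^2_{\rm loc}$, and Proposition \ref{prop-limit} applies with $G\equiv1$, that is, $F_+F_-=1/\cT$.

We identify $F_+$. Since $\partial_k\Theta(k;\bnu+ve_1)=2(v-V(k))$, (\ref{reflectionless}) gives, almost everywhere,
\[
|F_+|=1\quad\text{where }V<v,\qquad |F_+|=1/|T|\quad\text{where }V>v .
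\]
Each $i\kappa_j$ is a simple zero of exactly one of $F_\pm$, and there are no other zeros. By (\ref{Gamma}), $\Gamma_j(p_n)/t_n\to2\kappa_j(v_j-v)$. As $|F_{-,n}|=e^{\Gamma_j(p_n)}|F_{+,n}|$ at $i\kappa_{j,n}$, and both functions are bounded there, the zero belongs to $F_+$ exactly when $v_j>v$.

Next we pass to the limit in (\ref{rep}) for the function $f_+$ of $p_n$. By (\ref{logf}), (\ref{apriori}) and Lemma \ref{lem-compact}(b), the functions $\log|f_{+,n}|$ are uniformly integrable. So a subsequence converges weakly in $L^1(\sigma)$. Since $\mu_{j,n}\le\kappa_{j,n}$, Lemma \ref{lem-compact}(c) controls the tails of the products. Thus $F_+$ has a representation of the form (\ref{rep}). Taking boundary values shows that the weak limit is $\log|F_+|$. Therefore
\[
F_+(k)=\prod_{v_j>v}B_{\kappa_j}(k)\,\exp\int_{V(s)>v}\cK(k,s)\log\frac1{|T(s)|}\,d\sigma(s).
\]
Direct computation gives $-2\eta\log B_\mu(i\eta)=e_\eta(\mu)-e_1(\mu)$ and
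\[
-2\eta\,\cK(i\eta,s)\,d\sigma=\frac4\pi\Bigl(\frac{s^2}{s^2+\eta^2}-\frac{s^2}{s^2+1}\Bigr)ds .
\]
Hence $-2\eta\log F_+(i\eta)=\mathcal E_\eta(v)-\mathcal E_1(v)$.

On the other hand, write $w_\eta=w_\eta[p_n]$. By definition,
\[
-2\eta\log F_{+,n}(i\eta)=\int_0^\infty(2\eta w_\eta-2w_1)\,dx .
\]
By (\ref{miura}), the integrand equals $(w_\eta-w_1)'+w_\eta^2-w_1^2$. Since $w_\eta,w_1\to0$ in $L^2_{\rm loc}$, we may replace the cutoff at $0$ by a smooth step, integrate by parts, and restore the cutoff, with total error $o(1)$. This yields
\[
\int_0^\infty w_\eta[p_n]^2-\int_0^\infty w_1[p_n]^2\to\mathcal E_\eta(v)-\mathcal E_1(v)\qquad\text{for every }\eta\ge1 .
\]
As $\eta\to\infty$, both $\sup_n\|w_\eta[p_n]\|_{L^2}$ and $\mathcal E_\eta(v)$ tend to zero, by Lemma \ref{lem-miura} and (\ref{trace0}). This proves (\ref{energy}) for $\eta=1$, and then for every $\eta\ge1$.
\end{proof}

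\noindent{\bf Radiation Theorem:} {\em Let $u(t)$ solve (\ref{flow}) with real $u_0\in H^{-1}(\R)$, and let $\eta$ be sufficiently large in terms of $\|u_0\|_{H^{-1}}$. Let $\chi$ be smooth and real, with $\chi'$ of compact support. If $\{1,\dots,N\}$ is closed, then
\begin{multline}\label{radiation}
\limsup_{t\to\infty}\biggl|\,\Bigl\|\chi\Bigl(\frac xt\Bigr)\bigl(u(t)-S_N(u(t))\bigr)\Bigr\|_\eta^2
-\frac4\pi\int_0^\infty\frac{\chi(V(k))^2k^2}{k^2+\eta^2}\log\frac1{|T(k)|}\,dk\biggr|\\
\le C\Bigl(\kappa_{N+1}+\sum_{j>N}\kappa_j^3\Bigr),
\end{multline}
with $C$ independent of $N$. The right side vanishes if there are exactly $N$ eigenvalues, and it tends to zero as $N\to\infty$ if there are infinitely many.}

\begin{proof}
Under Assumption \ref{small} we may take any $\eta\ge1$. Consider the image of the measure $w_\eta[u(t)]^2dx$ under $x\mapsto x/t$. Its total mass is given by (\ref{trace0}), and its distribution function converges on a dense set by (\ref{energy}). With $\chi_t(x)=\chi(x/t)$, it follows that
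\begin{equation}\label{weak}
\int\chi_t^2\,w_\eta[u(t)]^2dx\to\sum_j\chi(v_j)^2e_\eta(\kappa_j)+\int\chi(V)^2d\omega_\eta .
\end{equation}
Let $t_n\to\infty$, and apply Proposition \ref{prop-profile} with $J=\{1,\dots,N\}$. Put
\[
W_a=w_\eta[P_a],\qquad \tilde w_n=w_\eta[u(t_n)]-\sum_aW_a(\cdot-y_{a,n}).
\]
By Lemma \ref{lem-local}, $\tilde w_n(\cdot+y_{a,n})\to0$ in $L^2_{\rm loc}$. So all cross terms in the square of $w_\eta[u(t_n)]=\tilde w_n+\sum_aW_a(\cdot-y_{a,n})$ tend to zero in $L^1$. By (\ref{trace}), $\|W_a\|_{L^2}^2=\sum_{J_a}e_\eta(\kappa_j)$. Also $y_{a,n}/t_n\to v_j$ for $j\in J_a$. Thus (\ref{weak}) and (\ref{miura}) give
\begin{gather}
\|\chi_{t_n}\tilde w_n\|_{L^2}^2\to\sum_{j>N}\chi(v_j)^2e_\eta(\kappa_j)+\int\chi(V)^2d\omega_\eta,\label{dec1}\\
u(t_n)-S_N(u(t_n))=(2\eta-\partial_x)\tilde w_n-\tilde w_n^2+o(1)\quad\text{in }H^{-1}.\label{dec2}
\end{gather}
Moreover $\|\chi_{t_n}(2\eta-\partial_x)\tilde w_n\|_\eta=\|\chi_{t_n}\tilde w_n\|_{L^2}+O(1/t_n)$.

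It remains to bound $\tilde w_n^2$. Let $y_n$ be any points with $|y_n-y_{a,n}|\to\infty$ for all $a$, and let $p$ be a local limit of $u(\cdot+y_n,t_n)$. By Propositions \ref{prop-rigid} and \ref{prop-profile}(c), Lemma \ref{lem-local} and (\ref{tail}), we have $0\le p\le4\kappa_{N+1}$. The function $w=w_\eta[p]=D^{-1}(p+w^2)$ is bounded and satisfies
\[
\|w\|_{L^\infty}\le\tfrac12\|p\|_{L^\infty}+\tfrac12\|w\|_{L^2}\|w\|_{L^\infty},
\]
so $\|w\|_{L^\infty}\le4\kappa_{N+1}$. Near the points $y_{a,n}$ we already know that $\tilde w_n\to0$. Hence $\limsup\|\tilde w_n\|_{L^2_{\rm ul}}\le C\kappa_{N+1}$. Finally,
\[
\|\tilde w_n^2\|_{H^{-1}}^2\le C\sum_{l\in\mathbb Z}\|\tilde w_n\|_{L^2(l,l+1)}^4\le C\|\tilde w_n\|_{L^2_{\rm ul}}^2\|\tilde w_n\|_{L^2}^2,
\]
and $\limsup\|\tilde w_n\|_{L^2}\le1/4$ by (\ref{dec1}) with $\chi=1$. Combining this with (\ref{dec1}) and (\ref{dec2}) proves (\ref{radiation}).
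\end{proof}

We finish by specializing to data near an $N$-soliton. We assume that its speeds are nonzero in the frame $\nu_1=0$, so that it separates from the small solitons which a perturbation may create. This holds in each single flow $t_l$, $l\ge2$. It also holds in the mixed flow of \cite{KP05}, where all $N$ speeds equal $\prod_j4\kappa_j^2$ in this frame.

\medskip
\noindent{\bf Asymptotic Stability Theorem:} {\em Let $U$ be an $N$-soliton with parameters $\kappa_1^0>\dots>\kappa_N^0>0$ and nonzero speeds in the flow (\ref{flow}). Let $s\in\{-1,0,1\}$. For every $\epsilon>0$ there is $\delta>0$ with the following property. If $u_0\in H^s$ and $\|u_0-U\|_{H^{-1}}<\delta$, then $|\kappa_j-\kappa_j^0|<\epsilon$ for $j\le N$, and there are $N$-solitons $U(t)$ with parameters $\kappa_1,\dots,\kappa_N$ such that, as $t\to\infty$:
\begin{itemize}
\item[(a)] $\limsup\|u(t)-U(t)\|_{H^{-1}_{\rm ul}}\le C\kappa_{N+1}<\epsilon$;
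\item[(b)] $\|u(t)-U(t)\|_{H^s(|x-v_jt|<\ell(t))}\to0$ for each $j\le N$ and every $\ell(t)=o(t)$;
\item[(c)] if $V\le0$, as for the KdV equation, then $\|u(t)-U(t)\|_{H^s(x>\epsilon t)}\to0$.
\end{itemize}}

\begin{proof}
We may assume that $2\epsilon$ is smaller than the moduli of the speeds of $U$. By continuity of the eigenvalues, for small $\delta$ we have $|\kappa_j-\kappa_j^0|<\epsilon$ and $|v_j|>\epsilon$ for $j\le N$. Likewise $C\kappa_{N+1}<\epsilon$, and $|v_j|<\epsilon/4$ for $j>N$. So $J=\{1,\dots,N\}$ is closed, and we take $U(t)=U_J(t)$ from (\ref{shape}). Then (a) follows from (\ref{resolution}) and (\ref{tail}).

Let $\chi$ vanish on $[-\epsilon/2,\epsilon/2]$. By Proposition \ref{prop-profile}, $\chi_t\psi_j^2\to0$ in $L^2$ for each $j>N$. Applying (\ref{radiation}) to larger and larger closed sets gives
\begin{equation}\label{window}
\lim_{t\to\infty}\|\chi_t(u(t)-U(t))\|_\eta^2=\int\chi(V)^2d\omega_\eta .
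\end{equation}
For (c), take $\chi=1$ on $[\epsilon,\infty)$ and $\chi=0$ on $(-\infty,\epsilon/2]$; the right side vanishes. For (b), take $0\le\chi\le1$ equal to $1$ near $v_j$ and supported in a small neighbourhood of $v_j$. The right side is then arbitrarily small, because $V$ is a nonconstant polynomial and $\omega_\eta$ is finite and has no atoms. This proves the case $s=-1$.

For $s=0,1$, the family $u(t)-U(t)$ is bounded and equicontinuous in $H^s$ by Lemma \ref{lem-miura}. The same holds for $\chi_t(u(t)-U(t))$, uniformly over cutoffs whose first two $x$-derivatives are bounded by $1$. On such a family, smallness in $H^{-1}$ implies smallness in $H^s$.
\end{proof}

\begin{remark}
For the fifth-order equation, $v_j=-16\kappa_j^4$ and $V(k)=-80k^4$. Every soliton has the speed of some radiation mode. By (\ref{window}), the windows in (b) cannot be given a width proportional to $t$ when $|T|<1$ almost everywhere near that mode.
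\end{remark}

\section{Summary}

We have proved soliton resolution for all dispersive flows of the KdV hierarchy and all real data in $H^{-1}(\R)$. The solution approaches the discrete part of its squared-eigenfunction expansion in the uniformly local norm. The solitons move according to (\ref{position}), and the radiation is distributed over velocities according to (\ref{radiation}). These results extend the description of time evolution in \cite{KP05} to large data without decay. They also extend asymptotic stability of $N$-solitons from $H^1$ and $L^2$ \cite{MMT02,AMV13} to $H^{-1}$, and from the KdV equation to the hierarchy. The method gives no rate in (\ref{resolution}) and does not determine the phase of the radiation. We do not know whether the error $O(t^{1/3})$ in (\ref{position}) is optimal.

\end{document}
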